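\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Every large Latin square has a duplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A duplex in a Latin square is a set of cells that meets every row, every column and every symbol exactly twice. Rodney conjectured that every Latin square has a duplex. We prove this for all sufficiently large orders. The proof turns Pula's signed duplex into a genuine one, using an absorber whose only obstructions are approximate characters of the square.
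\end{abstract}

\section{Introduction}

A \emph{Latin square} of order $n$ is an $n\times n$ array filled with $n$ symbols, each appearing once in every row and once in every column. A \emph{partial transversal} is a set of cells with distinct rows, columns and symbols, and a \emph{transversal} is one of size $n$. Euler observed that transversals need not exist. In the addition table of $\Z_n$ with $n$ even, the symbols of a transversal would sum both to $0$ and to $n/2$. Arithmetic of this kind is the main difficulty in finding spanning structures in an arbitrary Latin square. See \cite{MontSurvey,WanSurvey} for surveys.

\subsection{Transversals}

Ryser conjectured that every Latin square of odd order has a transversal, and Brualdi and Stein conjectured that one can always come within one cell of a transversal. The second statement is now known for large orders.

\begin{thm}[Montgomery \cite{MontRBS}]\label{thm:mont}
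Every Latin square of sufficiently large order $n$ has a partial transversal of size $n-1$.
\end{thm}

The missing row, column and symbol take up any arithmetic obstruction, so the proof does not have to decide whether one is present. For a structure with nothing left over, this must be decided.

\subsection{Duplexes}

A \emph{$k$-plex} is a set of cells meeting every row, column and symbol exactly $k$ times, and a $2$-plex is called a \emph{duplex}. Euler's argument excludes $k$-plexes for all odd $k$ \cite{Wan}, but says nothing for even $k$. Rodney \cite[p.~105]{CD} conjectured that every Latin square of order at least $2$ has a duplex. This has been checked up to order $9$ by Egan and Wanless \cite{EW}. For group tables it follows from the now proved Hall--Paige conjecture, by work of Vaughan-Lee and Wanless \cite{VW}. It also holds for almost all Latin squares, since these decompose into transversals by a theorem of Bowtell and Montgomery \cite{BM}. For arbitrary squares, Pula proved a signed version.

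\begin{thm}[Pula \cite{Pula}]\label{thm:pula}
The cells of every Latin square can be given integer weights so that each row, column and symbol has total weight $2$.
\end{thm}

We prove Rodney's conjecture for large orders.

\begin{thm}\label{thm:main}
There is $n_0$ such that every Latin square of order $n\ge n_0$ has a duplex.
\end{thm}

We use absorption to pass from a signed solution to a genuine one, a strategy familiar from the existence of designs \cite{Keevash}. Several ingredients come from earlier work. Switchers in arbitrary Latin squares were introduced by Montgomery \cite{MontRBS}, and we find ours by the walk-counting method of Janzer \cite{Janzer} and Janzer and Sudakov \cite{JS}. We combine them by Montgomery's distributive absorption \cite{MontTrees}, with a routing network as the template; compare the networks of M\"uyesser and Pokrovskiy \cite{MP}. Our gadget for choosing one of several options has the form of the local absorbers of Krueger and Staudinger \cite{KS}. The new parts are the description of the absorbable sets by approximate characters, and the proof that these characters never obstruct a duplex.

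\paragraph{Remark.} The proof does not give Ryser's conjecture. The second use of each row, column and symbol is needed in Lemmas~\ref{lem:interior} and~\ref{lem:degenerate} and in Proposition~\ref{prop:cover}. We make no attempt to estimate $n_0$.

\paragraph{Organization.} Section~\ref{sec:sketch} outlines the argument and Section~\ref{sec:prelim} collects tools. Sections~\ref{sec:switch} and~\ref{sec:abs} build the absorber. Section~\ref{sec:core} selects the cells on which it is used, and Section~\ref{sec:exc} deals with the other cells. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}.

\subsection{Notation}

We view a Latin square as a $3$-uniform hypergraph. Its vertex set $V$ has three \emph{sides} $R,C,S$ (rows, columns, symbols), and its edge set $E$ is the set of cells. Two vertices on different sides lie in exactly one cell. The \emph{star} $E_v$ is the set of cells containing $v$.

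Sets are identified with their indicator vectors. For $x\in\R^E$ let $\partial x(v)=\sum_{f\ni v}x(f)$. A vector in $\R^V$ is \emph{balanced} if its sums over the three sides agree. Functions on vertices or cells are extended additively, so $u(f)=\sum_{v\in f}u(v)$ and $w(M)=\sum_{f\in M}w(f)$. The weightings in Theorem~\ref{thm:pula} are
\[
\Omega_e=E_r+E_c+E_s-n\cdot\{e\}\qquad(e=rcs\in E),
\]
and indeed $\partial\Omega_e=2\cdot\one$.

A \emph{character} of an abelian group is a homomorphism to $\R/\Z$, and $\|t\|$ is the distance from $t$ to $\Z$. A finite subset of a group is \emph{dissociated} if its subset sums are distinct. Every element of a finite set is a $\{0,\pm1\}$-combination of any maximal dissociated subset.

We work with a sequence of Latin squares with $n\to\infty$, and pass to a subsequence a bounded number of times. Asymptotic notation refers to this sequence. Logarithms are natural and inessential roundings are omitted. Our parameters are
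\[
\ep=10^{-7},\qquad \gamma=\ep/10,\qquad Q=n^{1000\ep},\qquad n_j=n^{1/2+j\ep}\quad(j\ge1).
\]
Roughly, $n_1$ is the size of the leftover, $n_2$ of the reservoir, $n_4$ of the absorber, $n_5$ of a set that switchers can avoid, and $n_8$ of the set of exceptional vertices.

\section{Proof sketch}\label{sec:sketch}

We first discard $o(n^2)$ \emph{exceptional} cells, including all cells through a small vertex set $B$, so that the remaining set $H$ is rich in switchers. In $H$ we build an absorber for a reservoir $X$. It absorbs a set $X'\subseteq X$ provided that $\chi(X')$ is small for every $\chi:V(H)\to\R/\Z$ that is very small on all cells of $H$.

There are few such functions $\chi$. Up to small errors, they come from a labelling $\varphi$ by a finite abelian group that vanishes on the cells of $H$, and from at most one labelling $\psi$ by $\R/\Z$ that nearly vanishes on them. So we must choose an almost complete duplex whose leftover has $\varphi$-sum zero and $\psi$-sum close to zero.

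The weighting $\Omega_e$ has the correct sums, but has two defects. First, it has a negative entry. We show that, for a suitable $H$ and many $e$, the contribution of $H$ to its $\psi$-sum can be matched with room to spare by a nonnegative fractional duplex. Second, its exceptional cells all pass through the three vertices of $e$. We replace them by cells with essentially the same sums that cover no vertex more than twice. If very few vertices account for the arithmetic of the exceptional cells, we use a bipartite matching argument instead.

A random greedy process then rounds the fractional duplex, and the absorber finishes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Standard tools}

Besides the Chernoff--Hoeffding bounds, we use the following.
\begin{itemize}
\item \emph{Freedman's inequality} \cite{Freedman}. A martingale with jumps at most $b$ and predictable quadratic variation at most $v$ ever moves by $t$ with probability at most $2\exp(-t^2/(2v+2bt))$. We use it for compensated jump processes in continuous time.
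\item \emph{Haxell's theorem} \cite{Haxell}. If the vertices of a graph of maximum degree $\Delta\ge1$ are partitioned into sets of size at least $2\Delta$, then some independent set meets all of these sets.
\item \emph{The sunflower lemma} \cite{ER}. More than $r!p^r$ sets of size $r$ include $p$ sets whose pairwise intersections all coincide. Hence, if the ground elements have values in a finite abelian group $\Gamma$, any family of more than $|\Gamma|r!p^r$ sets of size $r$ yields $p$ disjoint nonempty sets of equal total value, each inside a member of the family.
\item \emph{Bene\v{s} networks} \cite{Benes}. For $N\ge2$ a power of two there is an acyclic digraph with $N$ inputs, $N$ outputs, $O(N\log N)$ nodes, and in- and out-degrees at most $2$, in which any $b$ inputs can be joined to any $b$ outputs by disjoint paths.
\end{itemize}

\subsection{Dense sets of cells}

Call a nonempty $H\subseteq E$ \emph{dense} if every vertex of $V(H)$ lies in $(1-o(1))n$ cells of $H$. For $u\in\R^{V(H)}$, the function $u_H:f\mapsto u(f)$ on $H$ is a \emph{potential}.

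\begin{lemma}\label{lem:solve}
Let $H$ be dense. For each balanced $b\in\R^{V(H)}$ there is a unique balanced $u$ with $\partial u_H=b$, and $\|u\|_p=O(\|b\|_p/n)$ for $p\in\{1,\infty\}$.
\end{lemma}

\begin{proof}
If $u$ has sum $\sigma$ on each side, then $n^{-1}\partial u_H$ differs from $u+(2\sigma/n)\one$ by a vector of $p$-norm $o(\|u\|_p)$. The sum of $u+(2\sigma/n)\one$ over a side is $(3-o(1))\sigma$. Hence $\|u\|_p=O(\|\partial u_H\|_p/n)$. So $u\mapsto\partial u_H$ is injective, and therefore bijective, on balanced vectors.
\end{proof}

It follows that $u_H=0$ only if $u$ is constant on each side. Also, each $\delta\in\R^H$ has an orthogonal decomposition
\begin{equation}\label{eq:proj}
\delta=\delta^\circ+u_H,\qquad \partial\delta^\circ=0,\qquad \|u\|_\infty=O(\|\delta\|_\infty),\qquad \|\delta^\circ\|_p=O(\|\delta\|_p)\quad(p=1,\infty).
\end{equation}

\begin{lemma}\label{lem:short}
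Let $H$ be dense. There are $Y\subseteq V(H)$ with $|Y|=O(\log n)$ and vectors $z_v\in\Z^H$ with $\|z_v\|_1=O(\log n)$, such that $\pi(v):=\{v\}-\partial z_v$ is supported on $Y$ for all $v\in V(H)$, and $z_v=0$ for $v\in Y$.
\end{lemma}

\begin{proof}
If two vertices of a cell of $H$ can be expressed in this way, then so can the third, using one more cell. Start with a single row in $Y$. Suppose that a set $A$ of at most $0.6n$ vertices on one side has been expressed. Add to $Y$ two random vertices of a second side. In expectation this expresses at least $(2-|A|/n-o(1))|A|\ge1.3|A|$ vertices of the third side. After $O(\log n)$ steps we have $0.6n$ vertices on one side, and two further steps give $0.59n$ on each side. Every vertex of $V(H)$ lies in a cell of $H$ with two of these.
\end{proof}

Fix a row $r_1$ and a column $c_1$ of $V(H)$. Let $G(H)$ be the quotient of $\Z^{V(H)}$ by $\partial\Z^H$, $r_1$ and $c_1$, and let $\varphi$ be the quotient map. A balanced integer vector lies in $\partial\Z^H$ if and only if $\varphi$ vanishes on it. The group $G(H)$ is finite by Lemma~\ref{lem:solve}. It is the quotient of $\Z^Y$ by the images under $\pi$ of the relations, which have norm $O(\log n)$. So Hadamard's inequality gives $\log|G(H)|=o(\log^2n)$.

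\subsection{Characters}

The next lemma uses dissociated sets in the manner of Chang \cite{Chang}.

\begin{lemma}\label{lem:char}
Let $\nu$ be a finitely supported probability measure on a finitely generated abelian group $\Gamma$, and let $A\subseteq\Gamma$ be finite. Suppose that dissociated subsets of $\{ja:a\in A,\ 1\le j\le k\}$ have size at most $d$, and that $\|\nu(\cdot+a)-\nu\|_1\le1/(625kd^2)$ for all $a\in A$. Call a character \emph{small} if $\|\chi(a)\|\le1/(10k)$ for all $a\in A$.
\begin{enumerate}[label=(\alph*)]
\item If $y\notin\operatorname{supp}\nu-\operatorname{supp}\nu$, then some small character has $\|\chi(y)\|>1/10$.
\item If $\Gamma$ is finite and $|\operatorname{supp}\nu|\le|\Gamma|/2$, then some small character is nontrivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the probability measure on characters given by the squared modulus of the Fourier transform of $\sqrt\nu$. Then
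\[
\int e^{2\pi i\chi(y)}\,d\sigma=\sum_x\sqrt{\nu(x)\nu(x+y)},\qquad 16\int\|\chi(y)\|^2\,d\sigma\le\|\nu(\cdot+y)-\nu\|_1 .
\]
Let $b_1,b_2,\dots$ be a maximal dissociated set of multiples $ja$. The expectation of $\sum_i\|\chi(b_i)\|$ is at most $1/100$, so this sum is at most $1/10$ with probability at least $0.9$. In that event $\|j\chi(a)\|\le1/10$ for all $j\le k$, so $\chi$ is small. In (a) the first integral is $0$, whereas $0.9\cos(\pi/5)>0.1$. In (b) the trivial character has measure at most $1/2$.
\end{proof}

\begin{lemma}\label{lem:dich}
Consider a family of vertex sets of size at most $9$, each with a value in an abelian group of order at most $n^2$. Let $\log^5n\le k\le t$. There is a set $U$ with $|U|\le t\log^2n$ for which one of the following holds, where $\Gamma'$ is generated by the values of the members avoiding $U$.
\begin{enumerate}[label=(\alph*)]
\item For every set $Z$ with $|Z|\le t$, there are at most $k$ disjoint members avoiding $U\cup Z$ whose subset sums cover $\Gamma'$.
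\item For some nontrivial character $\chi$ of $\Gamma'$, the values of the members avoiding $U$ lie in the \emph{arc} $A=\{g\in\Gamma':\|\chi(g)\|\le(\log^4n)/k\}$. Moreover $|\Gamma'|\ge k/\log^4n$ and $|A|\le3|\Gamma'|(\log^4n)/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting with $U=\emptyset$, add at most $10t$ vertices at a time as long as this shrinks $\Gamma'$. This happens $O(\log n)$ times. Suppose that (a) fails for $Z$, and put $\eta=20(\log n)/k$. Choose disjoint members avoiding $U\cup Z$ as long as each enlarges the set $\Sigma$ of subset sums by more than $\eta\min(|\Sigma|,|\Gamma'\setminus\Sigma|)$. This stops within $k$ steps, so it stops with $\Sigma\ne\Gamma'$. Add $Z$ and the chosen members to $U$, which leaves $\Gamma'$ unchanged. Lemma~\ref{lem:char}(b), applied to the uniform measure on the smaller of $\Sigma$ and its complement, gives $\chi$. Since $\chi$ is nonzero on some generator, its order is at least $k/\log^4n$. The last two bounds follow.
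\end{proof}

A \emph{box} is a set $N+\{0,a,\dots,(h-1)a\}$, where $N$ is a subgroup and the $h$ cosets are distinct. In a translate $g+N+\{0,\dots,(h-1)a\}$, the elements of $g+N+ja$ have \emph{index} $j$. If two elements of a translate have indices $j\ge j'$, then the first minus the second lies in the box. A finite group $\Gamma$ is covered by at most $2|\Gamma|/|T|$ translates of any box $T\subseteq\Gamma$.

If $A$ is an arc or a finite group, then
\begin{equation}\label{eq:box}
A\text{ is covered by at most }2|A|/Q+1\text{ translates of one box of size at most }2Q.
\end{equation}
Indeed, a group of order at least $Q$ contains a box of size between $Q$ and $2Q$: add generators until the order first reaches $Q$. Apply this to the group, or to $\ker\chi$ in the case of an arc. If $|\ker\chi|<Q$, take $N=\ker\chi$ and use consecutive cosets. A group of order less than $Q$ is itself a suitable box.

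\subsection{Almost perfect matchings}

We need a weighted version of the theorem of Alon, Kim and Spencer \cite{AKS}.

\begin{lemma}\label{lem:nibble}
Let $K$ be a $3$-uniform hypergraph on at most $6n$ vertices in which two edges share at most one vertex. Let $x:K\to[0,(\log^2n)/n]$ satisfy $|\partial x(v)-1|\le n^{-1/2}\log^3n$ for all $v$. Let $\delta:K\to[-\lambda,\lambda]$, and fix $O(n)$ vertex sets. Then $K$ has a matching $M$ with $\delta(M)=\ip{x}{\delta}+O(\lambda n_1)$ that leaves $O(n_1)$ vertices uncovered, of which $O(|A|n_1/n+n^\ep)$ lie in each fixed set $A$.
\end{lemma}

\begin{proof}
Define $p(t)$ by $p(0)=1$ and $p'=-(1+\eta)p$, where $\eta=n^{-1/2+\ep/2}/p$. Initially all vertices are alive, and an edge is alive if its vertices are. Let $d_v$ be the sum of $x(f)/p^2$ over live edges $f\ni v$. Each live edge $f$ joins $M$ at rate $x(f)/p^2$, which kills its vertices. Each live vertex $v$ is also killed at rate $1+\eta-d_v$. Stop when $p=n^{-1/2+\ep}$, or earlier if a live vertex has $|d_v-1|>\eta$.

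Every live vertex dies at rate exactly $1+\eta$. So the number of live vertices in a set $A$, divided by $p$, is a martingale. Applying Freedman's inequality up to each time at which $p$ halves, we find that with high probability this number stays below $2p|A|+\log^3n$, for the fixed sets and for $V(K)$.

Freeze $d_v$ just before $v$ dies. A live edge $f\ni v$ is destroyed without killing $v$ at rate $2(1+\eta)-2x(f)/p^2$. Thus the drift, the jumps and the variance rate of $d_v$ are all $O(\log^2n/(np^2))$. In the same way we get $|d_v-1|=O(n^{-1/2}\log^3n/p)=o(\eta)$ throughout, so the process does not stop early. The extra killing has rate at most $2\eta$, and $\int\eta\,dt=O(n^{-\ep/2})$. This bound is too weak by itself, but only $O(p|A|+\log^3n)$ vertices of $A$ are exposed to it, and $\int p\eta\,dt=o(n_1/n)$. The claims about uncovered vertices follow.

Finally let $\Phi$ be the sum of $x(f)\delta(f)/p^3$ over live edges. Its drift is $O(\lambda\log^2n/p^2)$, its jumps are $O(\lambda/p)$, and they occur at rate $O(np)$. Hence $p|\Phi-\ip{x}{\delta}|=O(\lambda\sqrt n\log^2n)$ throughout. The compensator of $\delta(M)$ is $\int p\Phi\,dt$, from which $\delta(M)$ deviates by $O(\lambda\sqrt n\log n)$. Since $\int p\,dt=1-O(n_1/n)$, we are done.
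\end{proof}

\section{Switchers}\label{sec:switch}

\begin{definition}
Let $f,f'\in H$ be distinct cells through a vertex $v$. A \emph{switcher} for $f,f'$ is a pair of matchings in $H$, each with at most $3\log n$ cells, whose vertex sets are $I\cup(f\setminus\{v\})$ and $I\cup(f'\setminus\{v\})$. We require that the \emph{interior} $I$ avoids $f\cup f'$, and that no cell of the matchings has two vertices in $f\cup f'$.

The cells $f,f'$ are \emph{linked} if every set of at most $n_5$ vertices is avoided by the interior of some switcher. The set $H$ is \emph{flexible} if, whenever $v\in f\in H$, the cell $f$ is linked to at least $0.7n$ cells of $H$ through $v$.
\end{definition}

Few deletions are needed to reach a flexible set.

\begin{lemma}\label{lem:peel}
Suppose that cells are deleted one at a time from a set $H\subseteq E$. Then at most $nn_5\log^5n$ cells $f$ have the following property: just before $f$ is deleted, for some $v\in f$, at least $n/5$ other cells of the current set through $v$ are not linked to $f$ in that set.
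\end{lemma}

\begin{proof}
Suppose not. We obtain distinct unlinked pairs $(f,f')$, and may assume that in a third of them the common vertex is a symbol. Represent the pair $(rcs,r'c's)$ by an edge $g$, with symbol $s$, between nodes $(r,r')$ and $(c,c')$. Let $U_g$ consist of $f\cup f'$ and a set of at most $n_5$ vertices witnessing that the pair is not linked. There are at most $2n^2$ nodes, so we can pass to a subgraph of minimum degree $d\ge n_5(\log^5n)/30$.

Say that $g$ \emph{blocks} the step from a node $w$ to a neighbour $z$ if $U_g$ contains the symbol of $wz$ or a vertex of $z$. Given $g$ and $w$, at most $q=3n_5$ steps are blocked.

Let $P_{wz}=(d_wd_z)^{-1/2}$ for adjacent nodes, where $d_w$ is the degree, and $P_{wz}=0$ otherwise. Weight a walk by the product of the entries along it. Put $k=\lceil\log(2n^2)\rceil$ and $h_j=\operatorname{tr}P^j$. Then $h_{2k}\ge1$, and H\"older's inequality gives $h_{2k-2}\le3h_{2k}$.

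Call a closed walk of length $2k$ \emph{bad} if, after rotation and possibly reversal, it reads $z,w,\dots,y,\dots,z$, with $k$ edges from $w$ to $y$, one of which blocks the step from $w$ to $z$. Fix the rotation and direction. If $P^{k-1}_{zy}\sqrt{d_w}\le100kP^k_{wy}\sqrt{d_z}$, then $P_{wz}P^{k-1}_{zy}\le100kP^k_{wy}/d$. Each walk from $w$ to $y$ blocks at most $qk$ choices of $z$, so these bad walks have weight at most $100qk^2h_{2k}/d$. The others have weight at most
\[
\frac1{100k}\sum_{z,y}(P^{k-1}_{zy})^2\sum_wP_{wz}\sqrt{d_w/d_z}=\frac{h_{2k-2}}{100k}.
\]
Summing over the $4k$ rotations and directions gives less than $h_{2k}$. So some closed walk is not bad.

On this walk, each $U_g$ avoids the symbols of the other edges and the vertices of the nodes other than the ends of $g$. In particular all these vertices are distinct. Let $g$ be an edge whose first cell is deleted earliest. Along the rest of the walk take first and second cells alternately, in both possible ways. These two matchings form a switcher for the pair represented by $g$. It is present at the time of that deletion and its interior avoids $U_g$, a contradiction.
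\end{proof}

\section{The absorber}\label{sec:abs}

Throughout this section $H$ is dense and flexible.

\begin{definition}
Let $X\subseteq V(H)$, and let $\cX$ be a family of subsets of $X$ with $\emptyset\in\cX$. A \emph{virtual $\cX$-absorber} is a $3$-uniform hypergraph $K$ with $X\subseteq V(K)$, together with a map $V(K)\to V(H)$ that fixes $X$ and sends edges to cells of $H$, such that
\begin{itemize}
\item no edge contains two vertices of $X$, and
\item for each $X'\in\cX$, some matching of $K$ has vertex set $(V(K)\setminus X)\cup X'$.
\end{itemize}
A vertex mapped to $v$ is a \emph{copy} of $v$. If the map is injective, $K$ is an \emph{$\cX$-absorber}.
\end{definition}

\subsection{From virtual absorbers to absorbers}

\begin{lemma}\label{lem:unfold}
Suppose that there is a virtual $\cX$-absorber $K$ of maximum degree at most $3$, with at most $n_4/\log^2n$ vertices. Let $|Z|\le n_5/2$. Then there is an $\cX$-absorber with at most $n_4$ vertices whose vertices outside $X$ avoid $Z$.
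\end{lemma}

\begin{proof}
We eliminate the vertices outside $X$ one at a time. Some new vertices are declared \emph{final}. Their images are kept distinct and outside $X\cup Z$. Let $u$ be a copy of $v$, with edges $\{u\}\cup p_i$ for $1\le i\le d$. We may replace $u$ by any gadget that, for each $i$, has a matching covering exactly $p_i$ and the gadget's own vertices.

First we replace each original vertex $u\notin X$ with $d\ne2$. Choose cells $va_ib_i$, $a_ib^*s_i$ and $a^*b_is_i'$ of $H$, for $i\le d$, such that $a^*,b^*$ and all $s_i,s_i'$ are distinct and unused. A random choice works, as $H$ is dense. Make these vertices final. For each $i$ add non-final copies of $v,a_i,b_i$, the three edges just listed, and an edge joining the copy of $v$ to $p_i$. For any $i$, there is now a matching covering $p_i$ and all new vertices except the pairs $\{s_j,s_j'\}$ with $j\ne i$.

For each $j<d$, add further non-final copies of $v,a^*,b^*,a_j,b_j,a_{j+1},b_{j+1}$, and the six listed edges with indices $j$ and $j+1$, using the final vertices $s_j,s_j',s_{j+1},s_{j+1}'$. These seven copies can be covered together with either $\{s_j,s_j'\}$ or $\{s_{j+1},s_{j+1}'\}$. So these $d-1$ pieces can cover any $d-1$ of the pairs, and the gadget is as required. Now every non-final vertex outside $X$ has degree $2$.

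Let $u$ be such a vertex, with edges mapped to $f_1,f_2$. Choose a cell $g\ni v$ linked to both, whose other two vertices are unused. Make those two vertices final. Attach a switcher for $f_1,g$ and one for $g,f_2$, with unused interiors, and make the interiors final. One switcher can cover $g\setminus\{v\}$ while the other covers its pair $p_i$. The degrees of the remaining non-final vertices do not change.

In the end we have $O(|V(K)|\log n)$ vertices, and no edge has two vertices in $X$.
\end{proof}

\subsection{Absorbable sets}

An \emph{approximate character} of $H$ is a map $\chi:V(H)\to\R/\Z$ with $\|\chi(f)\|\le1/n_3$ for all $f\in H$. Let $Y,z_v,\pi$ be given by Lemma~\ref{lem:short}.

\begin{prop}\label{prop:abs}
Let $X\subseteq V(H)\setminus Y$ with $|X|\le n_3$, and let $|Z|\le n_5/2$. Let $\cX$ consist of the sets $X'\subseteq X$ with $\|\chi(X')\|\le1/10$ for every approximate character $\chi$. Then there is an $\cX$-absorber with at most $n_4$ vertices whose vertices outside $X$ avoid $Z$.
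\end{prop}

\begin{proof}
Let $A=\{0\}\cup\{\pm\pi(f):f\in H\}\subseteq\Z^Y$, and write $jA$ for its $j$-fold sumset. There is $d=O(\log^2n)$ such that $|nA|\le2^d$ and dissociated subsets of $nA$ have size at most $d$. Hence some $j=O(n_3d^3)$ satisfies
\[
|(j+1)A|\le\bigl(1+1/(1250n_3d^2)\bigr)|jA|.
\]
Apply Lemma~\ref{lem:char}(a) to the uniform measure on $jA$, with $k=n_3$. A small character composed with $\pi$ is an approximate character, so $\pi(X')\in2jA$ for all $X'\in\cX$.

Let $b_1,\dots,b_m$ be a maximal dissociated subset of $2jA$, so $m\le d$. By the definition of $\pi$, we have $b_i=\partial z_i'$ with $z_i'\in\Z^H$ and $\|z_i'\|_1=O(j\log n)$. Consider the list consisting of $z_x$ for $x\in X$ and of all $\pm z_i'$. Since $X'=\sum_{x\in X'}\partial z_x+\pi(X')$, each $X'\in\cX$ equals $\sum\partial z$ over some sublist.

For each $z$ in the list take $|z(f)|$ disjoint copies of each cell $f$, signed according to $z(f)$. For each $v$, identify positive and negative copies of $v$ in pairs as far as possible. For $z=z_x$, one positive copy of $x$ remains, which we take to be $x$ itself. All other unpaired vertices are copies of vertices of $Y$, and we call them \emph{ports}. Given $X'$, use the positive edges for the vectors of its sublist and the negative edges for the other vectors. This covers all paired vertices, and exactly $X'$ within $X$. The number $m_y$ of uncovered ports over $y\in Y$ does not depend on $X'$.

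It remains to attach a gadget that covers any $m_y$ of the ports over $y$. Identify these ports with inputs of a Bene\v{s} network, delete the unused inputs, and designate $m_y$ outputs. Make every other node that is not an input or a designated output a new copy of $y$. Fix a cell $yab\in H$. For each non-input node $i$, add new copies of $a,b$. Form an edge from this pair and each copy of $y$ that is $i$ or an in-neighbour of $i$. Given $m_y$ ports, join them to the designated outputs by disjoint paths. Match the pair of a node on a path to the preceding node, and every other pair to its own node.

The result is a virtual absorber of maximum degree at most $3$ and order $n_3\log^{O(1)}n$. Apply Lemma~\ref{lem:unfold}.
\end{proof}

\section{Cores}\label{sec:core}

\begin{definition}
Let $F_0\subseteq E$ and $W\subseteq V$ satisfy $|F_0|=O(nn_6)$ and $|W|=o(n)$. Let $B$ be the set of vertices in more than $n^{1-2\ep}$ cells of $F_0$. Let $H$ consist of the cells that are not in $F_0$, avoid $B$, and are not contained in $W$. We call $H$ a \emph{core} if it is flexible.
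\end{definition}

Here $|B|=O(n_8)$, and $H$ is dense with $V(H)=V\setminus B$. Given $F_0$ and $W$, we obtain a core by repeatedly adding to $F_0$ a cell that violates flexibility, and updating $B$. Indeed, $H$ stays dense during the first $nn_6$ additions, so by Lemma~\ref{lem:peel} the process ends before then.

\subsection{There is at most one direction}

For a core $H$, let $\cL(H)$ be the set of $\delta\in\R^H$ such that $\partial\delta=0$ and, for some $\psi:V(H)\to\R/\Z$, we have $\delta(f)\equiv\psi(f)$ for all $f\in H$. This is the image of $\Z^H$ under the rational projection \eqref{eq:proj}, so it is a lattice.

\begin{lemma}\label{lem:trivial}
Let $\delta,\psi$ be as above, with $\|\delta\|_\infty\le10^{-3}$. Suppose that $\psi$ is within $10^{-3}$ of a constant on all but $o(n)$ columns, and likewise on symbols. Then $\delta=0$ and $\psi$ is constant on each side.
\end{lemma}

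\begin{proof}
Adding constants with sum zero to the three sides, we may take both constants to be $0$. By density, $\|\psi\|\le3\cdot10^{-3}$ on all rows, and then $\|\psi\|\le5\cdot10^{-3}$ everywhere. So $\delta=u_H$ for the small real lift $u$ of $\psi$. As $\partial\delta=0$, we get $u_H=0$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $0\le r\le2$, and let $\delta_1,\dots,\delta_r\in\cL(H)$ be linearly independent, with $\lambda_i=\|\delta_i\|_\infty\le1$. Then $|G(H)|\le n^{1+\ep/2}\lambda_1\cdots\lambda_r$.
\end{lemma}

\begin{proof}
Let $\psi_i$ correspond to $\delta_i$. Put $N_i=\lfloor\min(1/\lambda_i,n^2)\rfloor$, $\Gamma=G(H)\times\prod\Z_{N_i}$ and $J=\log^5n$. It suffices to show that $|\Gamma|\le2n(2J+1)^2$, so suppose otherwise.

Define $\theta(v)\in\Gamma$ to have coordinates $\varphi(v)$ and $N_i\psi_i(v)$, rounded to the nearest integer. Then $\theta(f)\in\{0\}\times[-3,3]^r$ for $f\in H$. Let $\nu$ be the law of $\theta(\rho)+\xi$, where $\rho$ is a uniform row outside $B$ and $\xi$ is uniform in $\{0\}\times[-J,J]^r$. For a symbol $s\notin B\cup W$, all but $O(n^{1-2\ep})$ cells of $E_s$ lie in $H$. So $\nu$ is within $O(1/J)$ in $\ell^1$ of the law of $-\theta(s)-\theta(c)+\xi$, for a uniform column $c\notin B$. Thus $\nu$ changes by $O(1/J)$ under translation by $\theta(s)-\theta(s')$, for symbols $s,s'\notin B\cup W$. The same holds for such columns, and for the $r$ unit vectors.

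Apply Lemma~\ref{lem:char}(b) with $k=1000$ and $d=\log^2n$. We obtain a nontrivial character $(g,y)\mapsto\chi_0(g)+\sum k_iy_i/N_i$ with $|k_i|\le10^{-4}N_i$. The pair $\sum k_i\delta_i$, $\chi_0\varphi+\sum k_i\psi_i$ satisfies the hypotheses of Lemma~\ref{lem:trivial}. Hence all $k_i$ vanish and $\chi_0\varphi$ is constant on each side. It vanishes at $r_1$, at $c_1$ and on $H$, so $\chi_0=0$, a contradiction.
\end{proof}

\subsection{Interior cells}

Let $E_W$ be the set of cells not contained in $W$; it is dense. Let $\cP$ be the set of $x:E_W\to[0,(\log n)/n]$ with $\partial x=2\cdot\one$. By Lemma~\ref{lem:solve}, $\cP$ contains a potential $x_0$ with all entries $(2+o(1))/n$.

Let $\delta\in\R^H$ be nonzero with $\partial\delta=0$, and extend it by zero to $E$. Put
\[
D=\|\delta\|_1/n,\qquad \mu=n^{-2\gamma}D,\qquad \tau(e)=\ip{\Omega_e}{\delta}=-n\delta(e).
\]
Let $[J_-,J_+]$ be the range of $\ip{x}{\delta}$ over $\cP$. It contains $\ip{x_0}{\delta}=0$. A cell $e$ is \emph{interior} if it avoids $W$ and $J_-+\mu\le\tau(e)\le J_+-\mu$.

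\begin{lemma}\label{lem:interior}
After passing to a subsequence, either there are at least $n^{2-\gamma}$ interior cells, or there are $W'\supseteq W$ with $|W'|=o(n)$ and $u'\in\R^V$ such that
\[
\sum_{f\not\subseteq W'}|\delta(f)-u'(f)|\le4n^{-\gamma}\|\delta\|_1 .
\]
\end{lemma}

\begin{proof}
Suppose that there are $o(n^2)$ interior cells. Changing the sign of $\delta$ if necessary, at least $(1/2-o(1))n^2$ cells avoid $W$ and have $\tau(e)<J_-+\mu$. Call them \emph{low}. The mean of $|\tau|$ is $D$, so $J_-\ge-3D$.

By linear programming duality there is $u\in\R^V$, which we may take to be balanced, such that
\[
J_-=\frac2n\,u(V)-\kappa\log n,\qquad\text{where }\Delta=n\delta-u_{E_W}\text{ and }\kappa=n^{-2}\sum_f\Delta^-(f).
\]
Here $\Delta^\pm$ are the positive and negative parts, and $\Delta=0$ outside $E_W$. Let $a^\pm(v)=\partial\Delta^\pm(v)/n$. For $e$ avoiding $W$,
\begin{equation}\label{eq:tau}
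\tau(e)-J_-=\kappa\log n+a^+(e)-a^-(e)-\Delta(e).
\end{equation}
If $\Delta^+(e)>0.9a^+(e)$, then $\sum_{v\in e}\Delta^+(e)/a^+(v)>8.1$ by the inequality between arithmetic and harmonic means. Summed over all $e$ with $\Delta^+(e)>0$, the left side is at most $3n^2$, so there are fewer than $0.38n^2$ such cells. Also $a^-(e)\le300\kappa$ for all but $0.01n^2$ cells. So \eqref{eq:tau} gives $(\log n-300)\kappa+0.1a^+(e)\le\mu$ for at least $0.1n^2$ low cells. Therefore $\kappa\le\mu$, and each side has at least $0.1n$ vertices with $a^+\le10\mu$.

If only $o(n)$ vertices have $a^+>n^{-\gamma}D$, add them to $W$ and take $u'=u/n$. This gives the second outcome. So assume that there are $\Omega(n)$ such vertices; we seek a contradiction.

By the pigeonhole principle there is $\alpha$, with $\mu\log n\le\alpha\le n^{-\gamma}D/\log n$, such that only $o(n)$ vertices have $\alpha<a^+\le\alpha\log n$. Call $v$ \emph{light} if $a^+(v)\le\alpha$ and \emph{heavy} otherwise. Call a cell \emph{mixed} if it has vertices of both kinds. There are $\Omega(n^2)$ mixed cells. Let $\bar\tau$ be the mean of $\tau$ over them, so $\bar\tau=O(D)$. We show that $\bar\tau$ is both close to $J_+$ and far from it.

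The sum of $\Delta^+$ over the mixed cells is at most $3\alpha n^2$. By \eqref{eq:tau}, only $o(n^2)$ of them are low, so all but $o(n^2)$ have $\tau>J_+-\mu$. To bound the others, note that $\ip{x_0}{\Delta}/n=-J_--\kappa\log n\le3D$. Thus $\|\Delta\|_1=O(n^2D)$, and Lemma~\ref{lem:solve} gives $\|u\|_1=O(nD)$. Summing $u(f)\le n\delta(f)+\Delta^-(f)$ over the cells of $E_W$ through $v$ gives $u(v)\le2a^-(v)+O(D)$. So every cell has $\tau(e)\ge-\Delta^+(e)-2a^-(e)-O(D)$. It follows that $\bar\tau\ge(1-o(1))J_+-o(D)$, and hence
\begin{equation}\label{eq:high}
\bar\tau\ge J_+-o(D).
\end{equation}

Next we show that the average $x$ of $\Omega_e$ over mixed cells has all entries $\Theta(1/n)$. The upper bound is clear. Let $m_R,m_C,m_S$ count the heavy vertices on each side, with $m_R=\Omega(n)$ the largest, say. Let $x_{RC}$ be the sum of $\Omega_e$ over cells whose row and column are of different kinds, and define $x_{CS},x_{SR}$ similarly. Their sum is twice the sum of $\Omega_e$ over mixed cells. For $f=rcs$ we have
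\[
x_{RC}(f)\ge
\begin{cases}
m_R+m_C&\text{if $r,c$ are light},\\
0.2n&\text{if $r,c$ are heavy},\\
m_R-m_C+|m_R-m_C|&\text{if $r$ is heavy and $c$ is light}.
\end{cases}
\]
In the last case the stars of $r$ and $c$ contain $n-m_C$ and $m_R$ of the summed cells, the star of $s$ contains at least $|m_R-m_C|$, and $n$ is subtracted. The symmetric bounds hold too, so all three functions are nonnegative. If $f$ has two heavy vertices, or if $r$ and another vertex are light, one of the functions is $\Omega(n)$ at $f$. Otherwise only $r$ is heavy, and $x_{RC}(f)+x_{CS}(f)\ge2(m_R-m_C)+m_C\ge m_R$. This proves the claim.

Restrict $x$ to $E_W$ and restore its degrees by adding a potential with entries $o(1/n)$. This keeps $\ip{x}{\delta}=\bar\tau$. By \eqref{eq:proj} for $E_W$, we can add $(c/n)(\operatorname{sign}\delta)^\circ$ and remain in $\cP$, for a small constant $c>0$. Hence $J_+\ge\bar\tau+cD$, contradicting \eqref{eq:high}.
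\end{proof}

\subsection{Choosing the core}

\begin{prop}\label{prop:core}
After passing to a subsequence, there is a core $H$ satisfying one of the following.
\begin{enumerate}[label=(\Roman*)]
\item No nonzero vector of $\cL(H)$ has sup norm at most $1/n_2$.
\item The vectors of $\cL(H)$ of sup norm at most $1/n_2$ are integer multiples of one vector $\delta$, with $0<\lambda:=\|\delta\|_\infty\le1/n_2$. For this vector $D\ge\lambda n_5$, and there are at least $n^{2-\gamma}$ interior cells.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any core $H$. If (I) fails, let $\delta$ be a shortest nonzero vector of $\cL(H)$. By Lemma~\ref{lem:rank}, all vectors of norm $O(1/n_2)$ are integer multiples of $\delta$, and $n^{-4}\le\lambda D\le1$.

Suppose that (II) also fails. If $D<\lambda n_5$, add to $F_0$ the at most $nn_6$ cells with $|\delta(f)|>\lambda n^{-\ep}$. Otherwise replace $W$ by the set $W'$ of Lemma~\ref{lem:interior}. Pass to a core $H'\subseteq H$, and let $\delta'=(\delta|_{H'})^\circ\in\cL(H')$. By \eqref{eq:proj}, one of $\lambda,D$ is multiplied by $O(n^{-\gamma})$ in going from $\delta$ to $\delta'$, and the other by $O(1)$. If $\delta'\ne0$ we repeat with $H'$. This can happen only a bounded number of times.

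Suppose that $\delta'=0$. Then $\delta=u_{H'}$ on $H'$, with $\|u\|_\infty=O(\lambda)$, so $\psi-u$ vanishes on the cells of $H'$. With $q=|G(H')|$, the function $q(\psi-u)$ is therefore constant on each side of $V(H')$. If $q\le n_1$, then Lemma~\ref{lem:trivial}, applied to $q\delta$ and $q\psi$, gives $\delta=0$. So $q>n_1$, and $H'$ satisfies (I) by Lemma~\ref{lem:rank}.
\end{proof}

\section{Exceptional cells}\label{sec:exc}

Fix a core $H$ and let $F=E\setminus H$. A \emph{cover} is a set $M$ of cells with $\partial M=2$ on $B$ and $\partial M\le2$ elsewhere. For $e\in H$, let $F(e)$ be the set of cells of $F$ that meet $e$. This is the part of $\Omega_e$ outside $H$, and $\partial F(e)=2$ on $B$.

In this section we fix an abelian group $\Gamma$ of order at most $n^{1+7\ep}$, a \emph{value} function $w:F\to\Gamma$, and a set $B'$ of $O(n_{11})$ vertices that we wish to use sparingly. We seek a cover with the same total value as $F(e)$.

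A cell is \emph{simple} if it has exactly one vertex in $B$. Greedily choose disjoint simple cells $d_v\ni v$ for $v\in B$. Replace $w(f)$ by $w(f)-\sum_{v\in f\cap B}w(d_v)$. This changes the totals of $F(e)$ and of every cover by the same amount, and now $w(d_v)=0$. Put $w=0$ on $H$. We call $w$ \emph{degenerate} if the values of the cells avoiding some set of at most $n^{1/5}$ vertices generate a group of order less than $n^{0.01}$.

Let $\hat f$ be the union of $f$ and the cells $d_v$ with $v\in f\cap B$. A set $U$ is \emph{closed} if $v\in U$ whenever $d_v$ meets $U$. Taking the closure at most doubles the size of a set, and $\hat f$ avoids a set exactly when $f$ avoids its closure. In that case $\hat f$ also avoids the closure.

Suppose that Lemma~\ref{lem:dich}, applied to the sets $\hat f$ with $f\in F$ avoiding a given closed set, has outcome (a). We then get a larger closed set $U$, the group $\Gamma'$ generated by the values of the cells avoiding $U$, and disjoint sets $\hat f_i$ avoiding $U$ whose subset sums cover $\Gamma'$. We call $Z=\bigcup\hat f_i$ a \emph{pool} for $U$.

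\begin{lemma}\label{lem:pool}
Let $Z$ be a pool for $U$, with $|U|+|Z|=o(n)$. Let $M_0$ consist of $o(n)$ cells meeting $U$, and suppose that $\partial M_0\le2$, with $\partial M_0=2$ on $B\cap U$ and $\partial M_0\le1$ on $Z$. For any $g\in\Gamma'$, we can extend $M_0$ to a cover by $O(|B|+|Z|)$ cells of $F$ of total value $g$. Outside $B\cup Z$, the new cells are disjoint and avoid $B'$ and $V(M_0)$.
\end{lemma}

\begin{proof}
Add $d_v$ for each $v\in B\cap Z$. Raise the degrees on $B\setminus U$ to $2$ greedily, using simple cells whose other vertices are unused and outside $U\cup Z\cup B'$. All these values lie in $\Gamma'$. Finally, for a suitable set of indices $i$, use $f_i$ in place of the cells $d_v$ with $v\in f_i\cap B$.
\end{proof}

\subsection{The degenerate case}

\begin{lemma}\label{lem:degenerate}
Suppose that $\Gamma=G(H)$, that $w$ is obtained by normalizing $f\mapsto\varphi(f\setminus B)$, and that $w$ is degenerate. Then there is a cover $M$ with $|M|=O(n_8)$ and $\varphi(2\cdot\one-\partial M)=0$, such that at most $\sqrt n$ vertices outside $B$ are covered twice or lie in a cell of $M\cap H$.
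\end{lemma}

\begin{proof}
Extend $\varphi$ to $B$ so that $\varphi(d_v)=0$. Then $w(f)=\varphi(f)$ for every cell. Apply Lemma~\ref{lem:dich} with $k=t=n^{1/4}$, outside the closure of the set witnessing degeneracy. The group is too small for outcome (b). So we get $U,\Gamma'$ and a pool $Z$, with $|U|,|Z|\le K:=n^{0.3}$.

We now work modulo $\Gamma'$, so $\varphi$ vanishes on all cells avoiding $U$. We shall choose one cell through each row and each column of $U$, with its other vertices outside $U$, such that these other vertices have total label $\varphi((R\cup C)\setminus U)$, counted with multiplicity.

For a side $P$, let $K_P=|P\cap U|$, and let $m_P(x)$ count the vertices of $P\setminus U$ with label $x$. The set $G_0$ of differences of labels on $P\setminus U$ is the same for all three sides. Indeed, any two rows outside $U$ lie in cells avoiding $U$ in a common column, and similarly for the other sides. The star of a symbol $s\notin U$ shows that $m_R$ is within $K$ in $\ell^1$ of $m_C(-\varphi(s)-\cdot)$. So translation by an element of $G_0$ changes $m_R$ by at most $2K$. Translation by a sum of two such elements cannot move the support of $m_R$ off itself, so $G_0$ is a group.

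Shift the labels of the three sides by constants with sum zero, so that those outside $U$ lie in $G_0$. This does not change $\varphi$ on balanced vectors. Averaging over translations shows that $h_P=n/|G_0|-m_P$ has $\ell^1$-norm $O(K)$ on $G_0$. Its sum is $K_P$.

Let $N_R(x)$ count the cells $rcs$ with $r\in U$, with $c,s\notin U$, and with $\varphi(c)+\varphi(s)=-x$. A row $r$ contains $n-K_C-K_S+b_r$ cells with $c,s\notin U$, where $b_r\ge0$ and $\sum b_r\le K^2$. Therefore, up to errors of $\ell^1$-norm $O(K^2)$,
\[
N_R(x)\approx(m_C*m_S)(-x)-(n-K_C-K_S)m_R(x)\approx nh_R(x).
\]
Define $N_C$ similarly. Then $N_R(x)-N_C(-x)\approx nq(x)$, where $q(x)=m_C(-x)-m_R(x)$ is integer-valued, has $\ell^1$-norm $O(K)$, and has sum $K_R-K_C$.

Form a bipartite multigraph with the rows of $U$ on the left and the columns of $U$ on the right. A cell counted by $N_R(x)$ is a half-edge of type $x$ at its row, and a cell counted by $N_C(-x)$ is one at its column. For each $x$ add $|q(x)|$ dummy nodes, on the left if $q(x)<0$ and on the right otherwise, each with $n$ half-edges of type $x$. The two classes now have the same size $O(K)$, and every node has between $n-K$ and $n$ half-edges. Join left and right half-edges of equal type; all but $O(K^2)$ are used. Delete all classes of fewer than $100K$ parallel edges. The maximum degree is at most $n$, and only $O(K^3)<n$ edges are missing from $n$-regularity. So K\H{o}nig's theorem gives a perfect matching.

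Choose among the parallel edges so that the cells belonging to different matching edges are disjoint outside $U$ and avoid $Z$. The types at the rows minus the types at the columns sum to $\sum_xq(x)x=-\varphi((R\cup C)\setminus U)$, as required.

Repeat for the pairs $(C,S)$ and $(S,R)$, with the same shifted labels, avoiding previously used vertices outside $U$. The resulting set $M_0$ covers $U$ twice and no vertex more than twice, and $\varphi(2\cdot\one-\partial M_0)\in\Gamma'$. Apply Lemma~\ref{lem:pool} with this element as $g$.
\end{proof}

\subsection{Adjusting the total}

In the remaining case we will make small errors in the total value. The next lemma supplies cells that cancel them.

\begin{lemma}\label{lem:adjust}
Let some cells be assigned values in $\Gamma$, and let $N\le\Gamma$ with $|N|<n^{0.01}$. There are a box $T$ and $O(\log n)$ elements $b_i$ with the following properties.
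\begin{itemize}
\item Each $b_i$ is the total of each of $n^{0.1}$ vertex-disjoint matchings of at most $30$ cells.
\item Each element of $T$ is congruent modulo $N$ to a sum of at most $2n^{0.01}$ of the $b_i$, with repetition allowed.
\item Either $|T|\ge n^{0.01}$, or $T$ is a subgroup containing the values of all the cells that avoid some set of $n^{1/5}$ vertices.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N'$ be generated by $N$ and the $b_i$ found so far, and suppose that $|N'|<n^{0.01}$. If the cells with values outside $N'$ contain no matching of size $n^{1/5}/3$, take $T=N'$. Otherwise fix such a matching. If $n^{0.15}$ of its values lie in one coset of $N'$, then $n^{0.1}$ of them are equal. If not, a $1-o(1)$ proportion of its $30$-subsets have no nonempty subset sum in $N'$, and we apply the sunflower lemma to those. Either way we find a new $b_i\notin N'$. When the order of the generated group first reaches $n^{0.01}$, take $T=N'+\{0,\dots,(h-1)b_i\}$ with $h=\lceil n^{0.01}/|N'|\rceil$.
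\end{proof}

\subsection{Spreading out three stars}

A cover $M$ is \emph{close to $e$} if $|M|\le n_{10}$ and all but $\sqrt n$ vertices $v\notin B$ satisfy
\[
\partial M(v)\le\max(1,\partial F(e)(v)),\qquad\text{and}\qquad\partial M(v)\le\partial F(e)(v)\ \text{ if }v\in B'.
\]

\begin{prop}\label{prop:cover}
Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item $a\in\Gamma$ has order at least $n^{0.01}$, and $\mathcal E=\{ja:0\le j\le n^{0.02}\}$.
\item $w$ is not degenerate, and $\mathcal E=\{0\}$.
\end{enumerate}
Then all but $n^{2-\ep/2}$ of the cells $e$ avoiding $W$ lie in $H$ and admit a cover $M\subseteq F$, close to $e$, with $w(F(e))-w(M)\in\mathcal E$.
\end{prop}

\begin{proof}
Choose $e$ uniformly at random. Its three vertices, the \emph{centres}, are pairwise independent. We ignore the outcomes in which $e$ meets $W$. All other outcomes that we discard have total probability $n^{-\ep}\log^{O(1)}n$. First discard those with $e\notin H$.

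\medskip\noindent\textbf{Step 1: permitted errors.}
We assign to each centre a box of size at least $n^{0.01}$, which is either fixed or a function of one other centre. In case (a) use $\{0,a,\dots,(\lceil n^{0.01}\rceil-1)a\}$. The rest of this step concerns case (b).

For a side $P$, consider the simple cells whose vertex in $B$ lies in $P$. Starting from the empty set, enlarge a closed set $U_P$ by closures of sets of at most $2n^{1/5}$ vertices, as long as this shrinks the group $\Gamma_P$ generated by the values of such cells avoiding $U_P$. Then $|U_P|\le n^{0.21}$.

Let $z\notin P$. Call $v\in B\cap P$ \emph{ready} if the cell $g_v$ through $v$ and $z$ is simple and avoids $U_P$. On average over $z$, only $O(n^{16\ep})$ vertices of $(B\cap P)\setminus U_P$ are not ready. So we may assume that there are at most $n^{1/5}$ when $z$ is a centre. Apply Lemma~\ref{lem:adjust}, with $N=0$, to the simple cells $f$ avoiding $U_P$ through ready vertices $v$, giving $f$ the value $w(f)-w(g_v)$. Call the resulting box $T(P,z)\subseteq\Gamma_P$. Both $f$ and $d_v$ are among these cells, and their assigned values differ by $w(f)$. So, by the choice of $U_P$, either $|T(P,z)|\ge n^{0.01}$ or $T(P,z)=\Gamma_P$.

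If $|\Gamma_P|\ge n^{0.01}$ for some $P$, assign to each centre the box $T(P,z)$, where $z\notin P$ is another centre. Otherwise put $N=\Gamma_R+\Gamma_C+\Gamma_S$. If $|N|\ge n^{0.01}$, assign $N$ to every centre. If not, apply Lemma~\ref{lem:adjust} to $F$, $w$ and $N$. As $w$ is not degenerate, the box has size at least $n^{0.01}$; assign it to every centre. We call the matchings from this last application \emph{fixed}, and add their vertices to $B'$. They do not depend on $e$, and neither do Steps 2 and 3.

\medskip\noindent\textbf{Step 2: restricting the values.}
Let $U_0=\emptyset$, $A_0=\Gamma$ and $J=1/(2\ep)-1$. For $j=1,\dots,J$ in turn, apply Lemma~\ref{lem:dich} with $k=n^{j\ep}$ and $t=n^{(j+1)\ep}$ to the sets $\hat f$ with $f\in F$ avoiding $U_{j-1}$. This gives a closed set $U_j\supseteq U_{j-1}$ with $|U_j|\le t\log^3n$. In outcome (b), the cells avoiding $U_j$ have values in an arc $A_j$, with $|A_j|\le n^{1+8\ep-j\ep}$.

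If outcome (a) occurs, stop and put $U=U_j$. We call this \emph{Case A}. There is a pool $Z$ for $U$, with $|Z|\le9n^{1/2-\ep}$ and $|U||Z|\le9n^{1-\ep}\log^3n$.

Otherwise we are in \emph{Case B}, which occupies the rest of this step. Put $Z=\emptyset$, and let $\Gamma_J,\chi$ define the last arc, so $|A_J|\le n_9$. For $f\in F$ avoiding $U_J\cup B\cup B'$, let $\xi(f)$ be the real lift of $\chi(w(f))$ nearest to $0$. Divide these cells into $O(\log n)$ \emph{classes}: one with $\xi=0$, and the others with $\xi$ of a fixed sign and $|\xi|$ in an interval $[\zeta,2\zeta)$.

We claim that there is $U^*\supseteq U_J\cup B\cup B'$, of size $O(n_{12}\log n)$, such that for each class $\cC$ and each power of two $k\le6n_9$, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The cells of $\cC$ avoiding $U^*$ take at most $n_{10}/k$ values.
\item Given between $k/2$ and $k$ cells of $\cC$ avoiding $U^*$, and any $n_{11}$ vertices, there is a matching in $\cC$ of size at most $n^{\ep/2}n_9$ that avoids these vertices and has the same total value.
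\end{enumerate}
We put into $U^*$ all sets produced by Lemma~\ref{lem:dich} below. The class $\xi=0$ has values in $\ker\chi$, of order at most $n_9$. So Lemma~\ref{lem:dich} with parameters $n^{\ep/2}n_9$ and $n_{11}$ gives (ii).

Consider another class. If it has no matching of size $n_{12}$, put the vertices of a maximal matching into $U^*$, which gives (i). Otherwise regard $(w(f),\xi(f))$ as an element of
\[
\widetilde\Gamma=\{(g,\xi)\in\Gamma_J\times\R:\chi(g)\equiv\xi\}.
\]
The sunflower lemma, with $r=3/\ep$, gives $2n_{11}$ disjoint nonempty matchings of at most $r$ cells with a common total $\tilde b\in\widetilde\Gamma$. The quotient $\widetilde\Gamma/\langle\tilde b\rangle$ has order $|\Gamma_J||\xi(\tilde b)|\le rn_9$. Distinct values in the class remain distinct in it, because $|\xi(\tilde b)|\ge\zeta$. So (i) holds if $k<4\log^5n$. For larger $k$, apply Lemma~\ref{lem:dich} in the quotient, with parameters $k/4$ and $n_{11}$. Outcome (b) gives (i). In outcome (a), at most $k/4$ cells give the required total modulo $\tilde b$. Comparing $\xi$-coordinates shows that the deficit is $i\tilde b$ with $i\ge0$, and that $i$ of the matchings with total $\tilde b$ have at most $2k$ cells altogether. This gives (ii) and proves the claim.

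\medskip\noindent\textbf{Step 3: options.}
\emph{Mark} the vertices of $U\cup B\cup B'$ in Case A, and those of $U^*$ in Case B. A cell of $F$ is \emph{relevant} if it meets $U$ and avoids $Z$ (Case A), or if it has a marked vertex (Case B). It is \emph{outer} if it avoids $U$ (Case A), or has no marked vertex (Case B).

The \emph{level} of a marked vertex is the least $j$ for which it lies in $U_j$, or $J+1$ if there is none. If a relevant cell has just one marked vertex, we call this vertex its \emph{root}. A cell with a root of level $j$ has value in $A_{j-1}$. Cover each $A_{j-1}$ as in \eqref{eq:box}, and assign each of its elements to one translate. A \emph{bundle} consists of the relevant cells with a given root and with values assigned to a given translate. A relevant cell is \emph{thin} if it has at least two marked vertices, or if fewer than $Q^4$ cells of its bundle have its value. Other relevant cells are \emph{thick}.

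We mark further vertices, updating these definitions, while either rule below applies.
\begin{itemize}
\item Mark any vertex in more than $n/Q^{10}$ thin cells.
\item In Case B, let $(\cC,k)$ satisfy (i). If the outer cells of $\cC$ with some value contain no matching of size $kn^\ep$, mark the vertices of a maximal matching of them.
\end{itemize}
While at most $n_{13}$ vertices are marked, there are at most $n^{1+23\ep}/Q$ bundles, each with at most $2Q$ values. So there are at most $3n^{1+23\ep}Q^4$ thin cells. A thin cell stays thin, so the first rule marks at most $Q^{15}$ vertices. The second marks $O(n_{11}\log^2n)$. Hence the process ends with fewer than $n_{13}$ marked vertices.

For a thick cell $f$, its \emph{exact options} are the cells of its bundle with the same value. Its \emph{upper} and \emph{lower options} are those whose index is at least, respectively at most, the index of $f$. Let $\rho(f)\ge Q^4$ be the smaller of the numbers of upper and lower options. Sorting a bundle by index shows that it contributes $O(\log n)$ to $\sum1/\rho(f)$. Thus
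\[
\sum_{f\text{ thick}}1/\rho(f)\le n^{1+24\ep}/Q .
\]
In Case B, fix a matching of size $kn^\ep$ for each pair $(\cC,k)$ satisfying (i) and each value still taken by an outer cell of $\cC$, as the second rule allows.

Colour the unmarked vertices red or blue at random, and give a cell a colour if all its unmarked vertices have that colour. Fix an outcome in which, for every thick cell, at least a tenth of the exact options are red, and at least a tenth of the upper options and of the lower options are blue. We also require a tenth of each matching just chosen to be blue.

A vertex $z\notin W\cup Z$ is \emph{typical} if it is unmarked and its star satisfies the following conditions. It has at most $n_9$ cells of $F$, all relevant or outer. It has at most $Q^5$ thin cells. Its thick cells satisfy $\sum1/\rho\le n^{-\ep}$. By Markov's inequality and the bound on $|U||Z|$, we may assume that the centres are typical.

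\medskip\noindent\textbf{Step 4: separating the thin cells.}
Independently of $e$, distribute the marked vertices at random among $Q^{20}$ parts, and the unmarked vertices among $Q^{20}$ other parts. Let $z$ be typical and let $f\ni z$ be thin. The \emph{packet} of $(z,f)$ consists of $f$ and the thick cells through $z$ whose roots lie in a part meeting $f\setminus\{z\}$. We say that it \emph{occupies} these parts. Its \emph{type} records the side of $z$ and, for each of the other two sides, the part containing the vertex of $f$ on that side.

A packet is \emph{good} if it has at most $\sqrt n/Q^7$ cells, its thick cells satisfy $\sum1/\rho\le Q^{-7}$, and no other thin cell through $z$ meets its parts outside $z$. Each packet is good with probability $1-O(Q^{-12})$. A good packet covers no marked vertex outside its parts. Within its parts, and off the side of $z$, it covers each marked vertex at most once, and it covers each vertex of $B\cap U$ (Case A) or of $B$ (Case B) exactly once.

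We may assume that all packets at the centres are good. By the first marking rule and pairwise independence, the expected number of unmarked vertices in thin cells at two centres is at most $Q^{-5}$. So we may also assume that the unmarked vertices of these thin cells, other than the centres, are distinct and lie in distinct parts.

Given a box of size at least $n^{0.01}$, cover $\Gamma$ by at most $2|\Gamma|n^{-0.01}$ translates, and assign each element to one of them. Call a good packet \emph{stuck} if fewer than $Q^{20}$ good packets of its type have their total in the same translate, with no greater index. There are at most
\[
12Q^{40}\cdot2|\Gamma|n^{-0.01}\cdot Q^{20}\le n^{0.997}
\]
stuck packets. Each centre is independent of its box, so we may assume that none of its packets is stuck for that box.

Replace each packet at a centre by one of its at least $Q^{20}$ alternatives, independently and uniformly. The alternatives belong to distinct vertices $z'$, and there are at most $3Q^5$ packets. So we can make the choices so that no chosen $z'$ lies in the thin cell of another new packet. Let $\cT$ be the list of cells obtained from $F(e)$ in this way. Each unmarked vertex now lies in at most one thin cell of $\cT$, and $w(F(e))-w(\cT)$ is a sum of at most $3Q^5$ elements of the boxes. In case (a) this difference lies in $\mathcal E$.

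\medskip\noindent\textbf{Step 5: cancelling the error in case (b).}
Call a matching from Step 1 \emph{available} if the following hold.
\begin{itemize}
\item It avoids $e$, the new thin cells and the occupied parts.
\item Each of its vertices outside $B$ lies in at most one cell of $F(e)$.
\item If it is fixed, then for each side $P$ and each of its vertices in $B\cap P$, both cells of $F(e)$ through that vertex are simple and avoid $U_P$.
\end{itemize}
For each $b_i$, only $O(Q^5)$ of its matchings meet $e$ or an old or new thin cell. Apart from this, a matching is unavailable with probability $O(n^{-2\ep})$. For the second condition, note that the matching depends on at most one centre, whereas each of its vertices lies in the stars of two centres. One of these two is independent of the matching. A vertex outside $B$ lies in at most $2n^{1-2\ep}$ cells of $F$ not contained in $W$, which gives the bound. Hence we may assume that a third of the matchings for each $b_i$ are available.

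To \emph{insert} an available matching, add it to $\cT$, and remove one cell of $\cT$ through each of its vertices $v\in B$. For a matching belonging to $T(P,z)$ we remove $g_v$, and the total increases by exactly $b_i$. For a fixed matching we remove either cell of $F(e)$, and the total increases by $b_i$ modulo $N$. The removed cells are simple, and they are still in $\cT$ because $v$ is not in an occupied part.

Insert disjoint matchings to cancel the error from Step 4. If all $\Gamma_P$ have order less than $n^{0.01}$, first cancel it modulo $N$, and then cancel the rest using the three boxes $T(P,z)=\Gamma_P$. We need fewer than $n^{0.02}$ cells, so the matchings can be chosen greedily. Now $w(\cT)=w(F(e))$.

\medskip\noindent\textbf{Step 6: placing the other cells.}
We keep the thin cells and the inserted cells. Each of them has a marked vertex, and each unmarked vertex lies in at most one of them. Below, ``thick'' and ``outer'' refer only to the other cells of $\cT$.

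In Case B, for each class $\cC$ having outer cells in $\cT$, choose the power of two $k$ such that their number lies in $(k/2,k]$. If (i) holds, give each of these cells $\rho=kn^\ep$, and take as its options the matching chosen for its value in Step 3. Over these cells and the thick cells of $\cT$, we have
\[
\sum1/\rho\le3n^{-\ep}+3Q^{-2}+O(n^{-\ep}\log n)=o(1).
\]
So, in increasing order of $\rho$, the $i$th cell has $\rho\ge1000i$. Go through them in this order. Reserve a blue upper and a blue lower option for each thick cell, and replace each of these outer cells by a blue option. Greedily, we can make the options of different cells disjoint on unmarked vertices, and distinct from the kept cells.

For a thick cell, the two reserved options change the value by $x^+\in N_0+j^+a_0$ and $x^-\in N_0-j^-a_0$. Here $N_0+\{0,\dots,(h-1)a_0\}$ is the box for its level, and $0\le j^\pm<h$. Sort the thick cells by level, $x^\pm$ and $j^\pm$; there are $O(Q^2)$ possibilities. If $j^+=0$, then $|N_0|$ upper options have total change zero. Otherwise $|N_0|j^-$ upper and $|N_0|j^+$ lower options do. These groups have at most $4Q$ cells, so we can replace all but $O(Q^3)$ thick cells without changing the total. Replace the remaining ones greedily by red exact options, again disjoint on unmarked vertices and distinct from the kept cells. Each has at least $Q^4/10$ such options.

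An unmarked vertex now lies in at most one kept cell and at most one option. Options of thick cells preserve roots. So the kept cells and options cover each marked vertex at most twice, and they cover each vertex of $B\cap U$ (Case A) or of $B$ (Case B) exactly twice.

In Case B, replace the remaining outer cells class by class using (ii), avoiding all vertices used so far. In Case A, discard the outer cells and the inserted cells that avoid $U$. Their total lies in the group covered by the pool. Of the cells left, only inserted cells can meet $Z$, so Lemma~\ref{lem:pool} completes the cover and restores the total.

In both cases we obtain a cover $M\subseteq F$ with $w(M)=w(\cT)$ and $|M|\le n_{10}$. The inequalities in the definition of closeness can fail only on $Z$, on the kept cells, and at the roots of the new packets. These are fewer than $\sqrt n$ vertices.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

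Suppose that there are Latin squares of arbitrarily large order with no duplex. Let $H$ be a core given by Proposition~\ref{prop:core}. In case (I) put $\delta=0$ and $\psi=0$. In case (II) let $\psi$ correspond to $\delta$, and put $\alpha(v)=\sum_{f\ni v}|\delta(f)|/n$. Then $\alpha(v)\le\lambda\le D/n_5$ and $\alpha(V)=3D$.

\paragraph{Covering the exceptional vertices.}
For $v\notin B$, let $\beta_v$ be the proportion of cells of $E_v$ that lie in $F_0$ or meet $B$. Then $\beta_v\le2n^{-2\ep}$ and
\[
\sum_{v\notin B}\beta_v^2=O\bigl(n^{-2\ep}|F_0|/n+|B|^2/n\bigr)=O(n_4).
\]
By Markov's inequality, all but $O(n^{2-\ep})$ cells $e$ avoiding $W$ have the following properties: $|F(e)|\le n_9$; at most $n_5/10$ vertices outside $B$ lie in two or more cells of $F(e)$; and, in case (II), $\alpha(V(F(e)))\le Dn^{-\ep}$. We choose $e$ among these cells.

In case (I), take $\Gamma=G(H)$, $w(f)=\varphi(f\setminus B)$ and $B'=\emptyset$. Obtain a cover $M$ from Lemma~\ref{lem:degenerate} or Proposition~\ref{prop:cover}(b), according to whether $w$ is degenerate.

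In case (II), take $\Gamma=G(H)\times\Z_m$, where $m=\lceil n^{6\ep}/\lambda\rceil$. Let $w(f)$ have coordinates $\varphi(f\setminus B)$ and $m\psi(f\setminus B)$, rounded to the nearest integer. Let $B'=\{v:\alpha(v)>D/n_{11}\}$. Since $\gamma<\ep/2$, we can apply Proposition~\ref{prop:cover}(a), with $a=(0,1)$, to an interior cell $e$, and obtain $M$.

In both cases $|\Gamma|\le n^{1+7\ep}$ by Lemma~\ref{lem:rank}. Since $2\cdot\one-\partial F(e)=\partial(\Omega_e|_H)$, we have
\begin{equation}\label{eq:phi}
\varphi(2\cdot\one-\partial M)=0 .
\end{equation}
In case (II) the rounding errors total $O(n_{10}/m)=O(Dn^{-\ep})$. Together with the closeness of $M$ to $e$, this gives
\begin{equation}\label{eq:psi}
\psi(2\cdot\one-\partial M)\equiv\tau(e)+O(Dn^{-\ep}),\qquad\alpha(V(M))=O(Dn^{-\ep}).
\end{equation}

\paragraph{The reservoir and the absorber.}
Let $Z$ be the set of vertices outside $B$ that are covered twice by $M$ or lie in a cell of $M\cap H$. Then $|Z|\le n_5/2$. Select vertices of $V(H)\setminus(Y\cup Z)$ independently with probability $n_2/n$, and then add a few to equalize the sides. This gives a balanced set $X$, with $|X|=O(n_2)$, such that each $v\in V(H)$ lies in at least $n^{4\ep}/2$ cells of $H$ whose other vertices are in $X$. Let $A\supseteq X$ be the vertex set of the absorber from Proposition~\ref{prop:abs}, and let $M_A$ be its matching on $A\setminus X$.

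\paragraph{A fractional completion.}
Put $b=2\cdot\one-\partial M-A$, a balanced vector with entries in $\{0,1,2\}$. Let $H^*$ consist of the cells of $H\setminus M$ that lie in the support of $b$ and have at most one vertex in $A$. This set is dense, and its vertex set is the support of $b$.

Given $x\in\cP$, give each $f\in H^*$ the weight
\[
\bigl((1-n^{-3\gamma})x(f)+n^{-3\gamma}x_0(f)\bigr)\prod_{v\in f}\frac{b(v)}2 .
\]
These weights are $\Omega(n^{-1-3\gamma})$, and their degrees differ from $b$ by $O(n^{-2\ep}\log n)$. By Lemma~\ref{lem:solve}, adding a small potential gives $x^*\ge0$ on $H^*$ with $\partial x^*=b$ and $\|x^*\|_\infty\le2(\log n)/n$.

In case (I), let $y=x_0^*$. In case (II), every cell of $H\setminus H^*$ meets $V(M)\cup A$, and $\alpha(A)\le\lambda n_4\le Dn^{-\ep}$. So \eqref{eq:psi} gives
\[
\ip{x^*}{\delta}=\ip{x}{\delta}+O(n^{-3\gamma}D\log n)=\ip{x}{\delta}+o(\mu).
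\]
Also $|\delta(M_A)|\le Dn^{-\ep}$. Apply this to points of $\cP$ attaining $J_-$ and $J_+$. Since $e$ is interior, a convex combination $y$ of the two resulting vectors satisfies
\begin{equation}\label{eq:target}
\ip{y}{\delta}\equiv\psi(2\cdot\one-\partial M)-\delta(M_A)\pmod1 .
\end{equation}

\paragraph{Rounding.}
Replace each vertex $v$ by $b(v)$ copies, and attach each cell of $H^*$ to a random copy of each of its vertices. With high probability every copy has $y$-degree $1\pm n^{-1/2}\log^3n$. Apply Lemma~\ref{lem:nibble}. For each $v\in X$, use as a fixed set the $O(n_2)$ copies of vertices that lie in a cell with $v$ and another vertex of $X$. We obtain $M_1\subseteq H^*$ leaving $O(n_1)$ copies uncovered, with $O(n^{3\ep})$ in each fixed set. In case (II) we also have $\delta(M_1)=\ip{y}{\delta}+O(\lambda n_1)$.

Each uncovered copy has at least $n^{4\ep}/2$ pairs in $X$ that complete it to a cell of $H$. Each such choice overlaps $O(n^{3\ep})$ other choices. Haxell's theorem gives a set $M_2\subseteq H$ that covers the uncovered copies using disjoint pairs in $X$. Let $X'$ be the part of $X$ outside these pairs. Then
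\[
2\cdot\one-\partial M-\partial M_1-\partial M_2=(A\setminus X)\cup X'=\partial M_A+X'.
\]

\paragraph{Absorbing.}
The set $X'$ is balanced, and $\varphi(X')=0$ by \eqref{eq:phi}. So $X'\in\partial\Z^H$. In case (II), \eqref{eq:target} gives $\|\psi(X')\|=O(\lambda n_1)$.

Let $\chi$ be an approximate character. Lift its values on $H$ to $[-1/n_3,1/n_3]$ and decompose the lift as in \eqref{eq:proj}. The first summand lies in $\cL(H)$ and has norm $O(1/n_3)$. So the lift equals $j\delta+u_H$, with $j\in\Z$ and $\|u\|_\infty=O(1/n_3)$. Here $j=0$ in case (I), and $|j|\lambda=O(1/n_3)$ in case (II). The function $\chi-j\psi-u$ vanishes on the cells of $H$, and hence on $X'$. Therefore
\[
\|\chi(X')\|=O(n_1/n_3+n_2/n_3)=o(1).
\]
By Proposition~\ref{prop:abs}, the absorber has a matching $M_3$ with vertex set $(A\setminus X)\cup X'$.

Together, $M,M_1,M_2,M_3$ cover every vertex exactly twice. No cell is used twice. The cells of $M_1$ lie outside $M$ and have at most one vertex in $A$. Those of $M_2$ have at least two vertices in $X$. Those of $M_3$ lie in $A$ and have at most one vertex in $X$. Finally, the cells of $M\cap H$ avoid $A$. So the union is a duplex, a contradiction. \qed

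\end{document}
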